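\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\NNN}{\mathcal N}
\newcommand{\PPP}{\mathcal P}
\newcommand{\BBB}{\mathcal B}
\newcommand{\VVV}{\mathcal V}
\newcommand{\HHH}{\mathcal H}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\title{Contractibility of bones and deformation spaces of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

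\begin{document}

\begin{abstract}
We show that bones of real polynomials with real critical points are contractible, in every degree and every codimension. This is the real form of a theorem on complex polynomials: Epstein's deformation space is contractible when the marked orbits end at critical points or at one fixed point. The corresponding statement for rational maps is known to be false. It follows that the varieties of polynomials defined by such critical relations, with marked points kept distinct, are aspherical. The proof uses a norm on vector fields in which the critical points of a polynomial move uniformly more slowly than its critical values.
\end{abstract}

\maketitle

\section{Introduction}

Monotonicity of entropy in a family of interval maps is tied to the global shape of the loci on which critical points satisfy given orbit relations. In the quadratic family, Thurston's rigidity theorem shows that such a locus is one point once the itinerary is prescribed, and monotonicity follows \cite{MT88}. With two parameters the loci are curves, called \emph{bones}, and the difficulty is to exclude closed ones. For real cubic maps the absence of such \emph{bone-loops} was conjectured in \cite{DGMT}, proved by Heckman \cite{Hec}, and used by Milnor and Tresser \cite{MT00} to show that the entropy level sets are connected. Gao \cite{Gao} excluded bone-loops for unimodal real quadratic rational maps, using the positive transversality of Levin, Shen and van Strien \cite{LSvS}; see also \cite{BMS}.

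These arguments concern curves. In higher degree, the connectedness of entropy level sets was obtained in \cite{BvS,Koz} from the rigidity of infinite kneading data, which bypasses bones. Our first result determines the homotopy type of bones of every dimension.

Fix $d\ge3$ and a sign. Let $\PPP$ be the space of real polynomials of degree $d$ whose leading coefficient has this sign and whose critical points $c_1<\dots<c_{d-1}$ are real and distinct. We normalize by an affine conjugacy so that $c_1=0$ and $c_2=1$. Put $v_i=f(c_i)$, and let $J_0,\dots,J_{d-1}$ be the components of $\R\setminus\{c_1,\dots,c_{d-1}\}$ from left to right. A map $f\in\PPP$ \emph{realizes} the word $w=(s_0,\dots,s_{k-1};j)$, of length $k\ge0$, if there is a point $p_w$ with
\[
f^i(p_w)\in J_{s_i}\quad(0\le i<k),\qquad f^k(p_w)=c_j .
\]
This point is then unique. A \emph{bone} is a subset of $\PPP$ defined by finitely many relations $v_i=p_w$.

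\begin{theorem}\label{thm:real}
Let $A$ be a finite set of words. The set of maps in $\PPP$ which realize all words of $A$ and satisfy a given system of conditions
\[
v_i=p_w,\qquad v_i<p_w\qquad\text{or}\qquad v_i>p_w\qquad(w\in A)
\]
is empty or contractible. In particular, every nonempty bone is contractible.
\end{theorem}

The theorem also applies to the set of maps whose critical values have given itineraries up to time $n$. The proof uses neither density of hyperbolicity nor quasisymmetric rigidity.

The same question has a complex form. Let $g:\C\to\C$ be a \emph{topological polynomial}, that is, an orientation preserving branched covering of degree $d\ge2$. Let $A\subset B$ be finite sets such that $|A|\ge2$ and $B$ contains $g(A)$ and the critical values of $g$. Write $T_A$ and $T_B$ for the Teichm\"uller spaces of the plane marked at $A$ and at $B$. Thurston's pullback map $\sigma$ and the forgetful map $\pi$ both send $T_B$ to $T_A$. Epstein \cite{Eps} introduced the \emph{deformation space}
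\[
\Def_A^B(g)=\{\xi\in T_B:\sigma(\xi)=\pi(\xi)\},
\]
for polynomials and for rational maps. It parametrizes the holomorphic maps with the same marked dynamics as $g$ on $A$. He showed that it is a manifold, outside the Latt\`es case, and asked whether it is contractible. For quadratic rational maps the answer is negative \cite{FKS}, and the space can be disconnected even when $A$ is a superattracting cycle \cite{HK}. For polynomials we prove that the answer is positive under the following hypothesis.

\begin{itemize}
\item[(H)] Every point of $A$ is critical or is mapped into $A$, and at most one point of $A$ is periodic with no critical point in its orbit.
\end{itemize}

\begin{theorem}\label{thm:complex}
If {\rm(H)} holds, then $\Def_A^B(g)$ is a strong deformation retract of $T_B$. In particular, it is nonempty and contractible.
\end{theorem}

Hypothesis (H) allows any system of relations $g^k(c_i)=c_j$, together with relations $g^k(c_i)=\beta$ for one fixed point $\beta$. Any number of critical points may be left free. If $A=B$ and every cycle in $A$ contains a critical point, the conclusion is the theorem of Thurston \cite{DH} combined with that of Berstein and Levy \cite{Lev}. We know of no earlier result of this kind for polynomials with $A\ne B$.

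Fix distinct points $a_0,a_1\in A$. Let $\Conf_B$ be the space of injections $y:B\to\C$ with $y(a_0)=0$ and $y(a_1)=1$, and define $\Conf_A$ in the same way. The polynomials with the critical relations of $g$ form a variety $\VVV$. Its points are the pairs $(f,y)$, with $f$ of degree $d$ and $y\in\Conf_B$, such that $f\circ y=y\circ g$ on $A$, the map $y$ sends the critical points of $g$ in $A$ to critical points of $f$, and $y$ sends the set of critical values of $g$ onto that of $f$.

\begin{corollary}\label{cor:aspherical}
If {\rm(H)} holds, every component of $\VVV$ is a $K(\pi,1)$ whose fundamental group injects into $\pi_1(\Conf_B)$.

In particular, for $d\ge3$ and $n\ge1$, the monic centered complex polynomials of degree $d$ with $d-1$ distinct critical values and with $f^k(c_i)\neq c_j$ for all $i,j$ and $1\le k\le n$ form a $K(\pi,1)$.
\end{corollary}

Without the conditions on $f^k(c_i)$, the last statement is the theorem of Lyashko and Looijenga \cite{Loo}. Theorem \ref{thm:models} below treats varieties on which the free critical values are allowed to collide.

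We run Thurston's iteration and let the free critical values move with an extremal quasiconformal deformation. This idea goes back to Rees \cite{Rees}, who used it for quadratic rational maps. The iteration does not expand the Teichm\"uller norm, but its contraction degenerates when marked points cluster. The new ingredient is a second seminorm, which measures the change of moduli additively and is halved at a critical point. The two combine, in the manner of the Lasota--Yorke inequality \cite{LY}, into a norm that is contracted uniformly in the polynomial and in the configuration. This step uses the totally ramified fixed point at infinity, so our results do not cover the rational family of \cite{Gao}.

\section{Uniform contraction for the pullback of vector fields}

\subsection{Vector fields}
By a \emph{vector field} we mean a function
\begin{equation}\label{eq:potential}
V(z)=-\frac1\pi\int_\C\mu(\zeta)\Big(\frac1{\zeta-z}-\frac z{\zeta-1}+\frac{z-1}\zeta\Big)\,dA(\zeta),\qquad\mu\in L^\infty(\C).
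\end{equation}
It is continuous, vanishes at $0$ and $1$, is $O(|z|\log|z|)$ at infinity, and satisfies $\bar\partial V=\mu$. We put $\|V\|=\|\mu\|_\infty$. Convergence of vector fields means locally uniform convergence with bounded norms. Equivalently, the coefficients $\mu$ converge in the weak-$*$ topology.

For a nonconstant polynomial $F$, let $F^*V$ be the vector field with coefficient $F^*\mu=(\mu\circ F)\ov{F'}/F'$. Then $\|F^*V\|=\|V\|$ and $(F_1\circ F_2)^*=F_2^*F_1^*$. Testing $F^*\mu$ on discs where $F$ is univalent shows that $F^*V$ is continuous in $(F,V)$. By Weyl's lemma and the growth at infinity,
\begin{equation}\label{eq:polynomial}
V\circ F-F'\cdot F^*V\quad\text{is a polynomial of degree at most }\deg F .
\end{equation}

For $z\neq w$ write $V[z,w]=(V(z)-V(w))/(z-w)$, and put
\[
W(V)=\sup_{z\in\C}\ \diam\{V[z,w]:w\ne z\}\in[0,\infty].
\]
Comparing $V[z,w]$ with $V[z,0]$, and then with $V[0,1]=0$, shows that $V$ is $2W(V)$-Lipschitz.

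\subsection{Extremal extensions}
Let $E\subset\C$ be a finite set containing $0$ and $1$. The integrable rational functions with poles in $E$ form the space
\[
Q(E)=\Big\{q(z)=\sum_{e\in E}\frac{r_e}{e-z}\ :\ \sum r_e=\sum r_e\,e=0\Big\},\qquad\|q\|=\frac1\pi\int_\C|q|\,dA.
\]
For a function $\eta:E\to\C$ vanishing at $0$ and $1$, put $\langle q,\eta\rangle=\sum r_e\,\eta(e)$, and let $\|\eta\|_E$ be the norm of this functional on $Q(E)$. If $\eta$ is the restriction of the field \eqref{eq:potential}, then $\langle q,\eta\rangle=\frac1\pi\int\mu q\,dA$.

By the Hahn--Banach theorem, $\eta$ extends to a vector field of norm $\|\eta\|_E$. If $\eta\ne0$ and $q$ maximizes $\re\langle q,\eta\rangle$ on the unit sphere of $Q(E)$, the coefficient of any such extension must be
\begin{equation}\label{eq:extremal}
\mu=\|\eta\|_E\,\bar q/|q| .
\end{equation}
So the extension is unique, and we denote it by $\ext\eta$. The number $\|\eta\|_E$ depends continuously on $\eta$ and on the points of $E$, as long as these stay distinct. By uniqueness and weak-$*$ compactness, so does $\ext\eta$. If $E$ and $\eta$ are real, then $\ext\eta$ commutes with complex conjugation.

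We say that $E$ is \emph{adapted} to a polynomial $F$ if all points of $E$ that are not critical for $F$ have the same image under $F$. The following is the main estimate. We prove it in the Appendix.

\begin{proposition}\label{pro:contraction}
Given integers $D,N\ge2$, there are $R>0$ and $\lambda<1$ such that the norm
\[
\NNN(V)=\max\{\|V\|,\ W(V)/R\}
\]
has the following properties whenever $2\le\deg F\le D$ and $|E|\le N$.
\begin{enumerate}
\item $\NNN(\ext\eta)$ is finite, and locally bounded as a function of $(E,\eta)$.
\item $\NNN(F^*V)\le2\,\NNN(V)$.
\item If $E$ is adapted to $F$, then $\NNN\big(\ext(F^*V|_E)\big)\le\lambda\,\NNN(V)$.
\end{enumerate}
\end{proposition}

\subsection{Thurston's iteration with free critical values}\label{sec:flow}
Let $A$ be a finite set with two distinguished elements $a_0\ne a_1$. Let $A_c\subset A$, and let $\alpha:A\setminus A_c\to A$ be a map with at most one periodic point. Denote by $X$ the space of triples $(f,x,y)$, with $f$ a polynomial of degree $d$ and $x,y\in\Conf_A$, such that
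\[
f'(x(a))=0\quad(a\in A_c),\qquad f(x(a))=y(\alpha(a))\quad(a\notin A_c).
\]
Thus $x$ marks the source and $y$ marks the target. The triple is a marked dynamical system exactly when $x=y$. A \emph{datum} is a quadruple $(f,x,y,\gamma)$, where $(f,x,y)\in X$ and $\gamma:[0,1]\to\Conf_A$ is a $C^1$ path from $y$ to $x$. Paths carry the $C^1$ topology.

\begin{proposition}\label{pro:flow}
To each datum one can assign homeomorphisms $\Phi_s,\Psi_s$ of $\C$, for $s\in[0,\infty]$, which fix $0$ and $1$, equal the identity for $s=0$, and depend continuously on $s$ and on the datum. With
\[
f_s=\Phi_s\circ f\circ\Psi_s^{-1},\qquad x_s=\Psi_s\circ x,\qquad y_s=\Phi_s\circ y,
\]
they have the following properties.
\begin{enumerate}
\item $(f_s,x_s,y_s)\in X$ for all $s$.
\item $y_s=\gamma(s)$ for $s\le1$, and $y_{s+1}=x_s$ for all $s$. In particular $x_\infty=y_\infty$.
\item If $\gamma$ is constant, then $\Phi_s$ and $\Psi_s$ are the identity. If the datum is real, they commute with complex conjugation.
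\end{enumerate}
\end{proposition}

\begin{proof}
Put $L=|A|$, and take $\NNN$ and $\lambda$ from Proposition \ref{pro:contraction} with $D=d^L$ and $N=L$. We construct $\Phi_s$ and $\Psi_s$ on the intervals $[m,m+1]$ in turn.

\emph{One step.} Suppose that $\Phi_m$ and $\Psi_m$ are known. Suppose also that we have vector fields $V_{m,t}$, for $t\in[0,1]$, which are continuous in $t$ and in the datum, with $\NNN(V_{m,t})$ locally bounded. By \eqref{eq:polynomial},
\begin{equation}\label{eq:ode}
\frac{d}{dt}f_{m+t}=V_{m,t}\circ f_{m+t}-f_{m+t}'\cdot\wt V_{m,t},\qquad\wt V_{m,t}:=f_{m+t}^*V_{m,t},
\end{equation}
is an ordinary differential equation with continuous right side on the space of polynomials of degree $d$. It has a local solution starting at $f_m$. Along any solution, the fields $V_{m,t}$ and $\wt V_{m,t}$ are $4R\,\NNN(V_{m,t})$-Lipschitz. Their flows $\phi_t$ and $\psi_t$ are therefore bi-Lipschitz homeomorphisms of $\C$ fixing $0$ and $1$. Equation \eqref{eq:ode} says that $f_{m+t}$ sends trajectories of $\wt V_{m,t}$ to trajectories of $V_{m,t}$. Hence
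\[
f_{m+t}=\phi_t\circ f_m\circ\psi_t^{-1}.
\]
This keeps $f_{m+t}$ in a compact set of polynomials of degree $d$, so the solution exists on $[0,1]$.

The solution is unique. Indeed, if $\hat f_{m+t}$ is another one, with flow $\hat\psi_t$, then $h=\hat\psi_t\circ\psi_t^{-1}$ satisfies $\hat f_{m+t}\circ h=f_{m+t}$. So $h$ is conformal, and it fixes $0$ and $1$. Uniqueness implies that the solution, and with it the flows, depend continuously on the datum. We put $\Phi_{m+t}=\phi_t\circ\Phi_m$ and $\Psi_{m+t}=\psi_t\circ\Psi_m$. Then (1) holds on $[m,m+1]$.

\emph{Choice of the fields.} Let $V_{0,t}$ be the extremal extension of the velocity $\dot\gamma(t)$, viewed as a function on $\gamma(t)(A)$. Then put
\[
V_{m+1,t}=\begin{cases}
\ext\big(\wt V_{m,t}|_{x_{m+t}(A)}\big)&\text{if $L$ divides $m+1$},\\
\wt V_{m,t}&\text{otherwise}.
\end{cases}
\]
For each $a\in A$, the curve $t\mapsto\gamma(t)(a)$ is a trajectory of $V_{0,t}$. Hence $y_t=\gamma(t)$, and $y_1=x_0$. Similarly, $t\mapsto x_{m+t}(a)$ is a trajectory of $V_{m+1,t}$. So $y_{m+1}=x_m$ implies $y_{m+1+t}=x_{m+t}$. By induction, (2) holds for finite $s$.

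\emph{Convergence.} Let $m$ be a multiple of $L$, fix $t$, and put
\[
F=f_{m+t}\circ f_{m+1+t}\circ\dots\circ f_{m+L-1+t},\qquad E=x_{m+L-1+t}(A).
\]
Then $\wt V_{m+L-1,t}=F^*V_{m,t}$. By (1) and (2), the polynomial $f_s$ sends $x_s(a)$ to $x_{s-1}(\alpha(a))$ for $a\notin A_c$ and $s\ge1$. If $\alpha^j(a)\in A_c$ for some $j<L$, it follows that the point of $E$ labelled by $a$ is critical for $F$. Otherwise $\alpha^L(a)$ is the unique periodic point $\beta$ of $\alpha$, and $F$ sends that point of $E$ to $y_{m+t}(\beta)$. Thus $E$ is adapted to $F$.

Proposition \ref{pro:contraction}(3) now gives $\NNN(V_{m+L,t})\le\lambda\,\NNN(V_{m,t})$. The fields in between are pullbacks of $V_{m,t}$ by polynomials of degree at most $D$. By Proposition \ref{pro:contraction}(2),
\[
\NNN(V_{k,t}),\ \NNN(\wt V_{k,t})\ \le\ 2\lambda^{\lfloor k/L\rfloor}\,\NNN(V_{0,t})\qquad(k\ge0).
\]
The Lipschitz constants of these fields are therefore summable in $k$, locally uniformly in the datum. Hence $\Phi_s$ and $\Psi_s$ are uniformly bi-Lipschitz, and converge to homeomorphisms $\Phi_\infty$ and $\Psi_\infty$ that depend continuously on the datum. The map $f_\infty$ is a limit of polynomials and has topological degree $d$. So (1) and (2) hold for $s=\infty$.

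If $\gamma$ is constant, all the fields vanish. If the datum is real, the uniqueness of extremal extensions and of solutions to \eqref{eq:ode} shows that every step commutes with complex conjugation. This proves (3).
\end{proof}

\section{Contractibility of bones and deformation spaces}

For the real theorem we use the parametrization of $\PPP$ by critical values \cite[Lemma 3.1]{MT00}. The map $f\mapsto(v_1,\dots,v_{d-1})$ is a bijection from $\PPP$ onto the open convex set $\Delta\subset\R^{d-1}$ on which the differences $v_{i+1}-v_i$ have the alternating signs prescribed by the leading coefficient. It is continuous, hence a homeomorphism by invariance of domain. We write $f_v$ for the map with critical values $v$. We also put $v_0=f(-\infty)$ and $v_d=f(+\infty)$; these lie in $\{\pm\infty\}$ and do not depend on $f$.

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $\BBB$ be the set in the statement, and assume that it is nonempty. Denote by $A_c$ the set of all words of length zero, and by $\alpha$ the operation that deletes the first letter. We may enlarge $A$, without changing $\BBB$, so that it contains $A_c$ and is closed under $\alpha$. Then $\alpha$ has no periodic point. Let $a_0$ and $a_1$ be the words that represent $c_1$ and $c_2$.

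The order of the points $p_w$ does not depend on the map. Two words are ordered by their first letters. If both begin with the same interval $J_s$, they are ordered as their images under $\alpha$, or in the opposite way, according as the maps of $\PPP$ increase or decrease on $J_s$. We give $A$ this order.

Let $\Omega\subset\R^A\times\Delta$ be the set of pairs $(y,v)$ such that
\begin{itemize}
\item $y$ is strictly increasing, with $y(a_0)=0$ and $y(a_1)=1$;
\item if $w\in A\setminus A_c$ has first letter $s$, then $y(\alpha(w))$ lies strictly between $v_s$ and $v_{s+1}$;
\item the conditions defining $\BBB$ hold with $y(w)$ in place of $p_w$.
\end{itemize}
These conditions are linear, so $\Omega$ is convex. There is a continuous map $\iota:\BBB\to\Omega$, given by $\iota(f)=((p_w)_{w\in A},v)$.

Take $(y,v)\in\Omega$ and put $f=f_v$. For $w\in A_c$, let $x(w)$ be the corresponding critical point of $f$. For any other $w$, with first letter $s$, let $x(w)$ be the preimage of $y(\alpha(w))$ in $J_s$. By the definition of the order, $x$ is strictly increasing. The segment $\gamma(t)=(1-t)y+tx$ therefore lies in $\Conf_A$. We obtain a real datum $(f,x,y,\gamma)$ that depends continuously on $(y,v)$.

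Apply Proposition \ref{pro:flow}. The maps $\Phi_\infty$ and $\Psi_\infty$ restrict to increasing homeomorphisms of $\R$. Hence $f_\infty\in\PPP$, its critical values are the points $\Phi_\infty(v_i)$, and each $x_\infty(w)$ is the critical point, or lies in the interval, named by the first letter of $w$. Since $x_\infty=y_\infty$, induction on the length of $w$ shows that $f_\infty$ realizes $w$ at the point $\Phi_\infty(y(w))$. As $\Phi_\infty$ preserves order, $f_\infty\in\BBB$.

We have defined a continuous map $r:\Omega\to\BBB$, by $r(y,v)=f_\infty$. On $\iota(\BBB)$ the path $\gamma$ is constant, so $r\circ\iota$ is the identity. Thus $\BBB$ is a retract of a convex set, and it is contractible.
\end{proof}

A point of $T_B$ is the class $[\phi]$ of an orientation preserving homeomorphism of $\C$ with $\phi(a_0)=0$ and $\phi(a_1)=1$, modulo isotopy relative to $B$. The space $T_B$ is diffeomorphic to a Euclidean space, and $[\phi]\mapsto\phi|_B$ is the universal covering of $\Conf_B$. The same holds for $T_A$. Given $\xi=[\phi]\in T_B$, there is a unique homeomorphism $\psi$, normalized in the same way, such that $f=\phi\circ g\circ\psi^{-1}$ is a polynomial. Then $\sigma(\xi)=[\psi]$ and $\pi(\xi)=[\phi]$ in $T_A$. The polynomial $f$ and the point $\sigma(\xi)$ depend continuously on $\xi$; see \cite{DH,Koch}.

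\begin{proof}[Proof of Theorem \ref{thm:complex}]
Let $A_c$ be the set of critical points of $g$ in $A$, and let $\alpha$ be the restriction of $g$ to $A\setminus A_c$. By (H), we are in the setting of Subsection \ref{sec:flow}.

Fix a diffeomorphism of $T_A$ with a Euclidean space. For $\xi=[\phi]\in T_B$, let $\gamma$ be the projection to $\Conf_A$ of the segment from $\pi(\xi)$ to $\sigma(\xi)$. The datum $(f,\psi|_A,\phi|_A,\gamma)$ depends continuously on $\xi$. With the homeomorphisms of Proposition \ref{pro:flow}, put
\[
\xi_s=[\Phi_s\circ\phi]\in T_B,\qquad s\in[0,\infty].
\]
This is the lift, starting at $\xi$, of the path $s\mapsto\Phi_s\circ\phi|_B$ in $\Conf_B$. So it is continuous in $(s,\xi)$. Since $\Phi_s\circ\phi\circ g=f_s\circ\Psi_s\circ\psi$, we have $\sigma(\xi_s)=[\Psi_s\circ\psi]$.

For $s\le1$ the path $\pi(\xi_s)$ lifts $\gamma$, so $\pi(\xi_1)=\sigma(\xi_0)$. The paths $\pi(\xi_{s+1})$ and $\sigma(\xi_s)$ thus start at the same point of $T_A$. They have the same projection $y_{s+1}=x_s$, so they coincide. Letting $s\to\infty$ gives $\xi_\infty\in\Def_A^B(g)$. If $\xi$ already lies in $\Def_A^B(g)$, then $\gamma$ is constant and $\xi_s=\xi$ for all $s$.
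\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:aspherical}]
Let $\HHH$ be the space of triples $(f,x,y)$, with $f$ of degree $d$, $x\in\Conf_A$ and $y\in\Conf_B$, such that $f\circ x=y\circ g$ on $A$ and $y$ sends the set of critical values of $g$ onto that of $f$. This is a Hurwitz space, and the projection $\HHH\to\Conf_B$ is a covering; see \cite{Koch}. The local degrees of $f$ at the points $x(a)$ are locally constant on $\HHH$. So $\VVV$ is open and closed in the locus $\VVV'=\{x=y|_A\}$.

Fix a component $\VVV_0$ of $\VVV$. If $(f,y)\in\VVV_0$, then $(f,y(A),y(B))$ also satisfies (H). We may therefore assume that $g$, marked by the inclusion of $B$, is itself a point of $\VVV_0$. The map $\xi\mapsto(f,\psi|_A,\phi|_B)$ is the universal covering of the component of $\HHH$ that contains $\VVV_0$. The preimage of $\VVV'$ is the set on which $\sigma$ and $\pi$ have the same projection to $\Conf_A$. Since $T_A\to\Conf_A$ is a covering, $\Def_A^B(g)$ is open and closed in this preimage. By Theorem \ref{thm:complex}, it is a contractible covering space of $\VVV_0$. A loop in $\VVV_0$ that is null-homotopic in $\Conf_B$ lifts to a closed loop in $\Def_A^B(g)$, so it is null-homotopic in $\VVV_0$. This proves the first assertion.

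Let $U$ be the set of polynomials in the second assertion. It is the complement of a hypersurface in $\C^{d-1}$, hence connected. Take $g\in U$. Let $A$ be the set of critical points of $g^n$, and let $B$ be its union with the critical values of $g$. Then (H) holds. The conditions defining $U$ say that $g^n$ has $d^n-1$ distinct critical points, that $g$ has $d-1$ distinct critical values, and that these two sets are disjoint. So $\VVV$ consists of the affine conjugacy classes of maps in $U$, with a labelling of these points. The labelled maps in $U$ form a covering of $U$. They also form a covering of $\VVV$, whose sheets are the $d-1$ monic centered normalizations. Hence $U$ has a contractible universal covering.
\end{proof}

Proposition \ref{pro:flow} does not require the free critical values to stay apart, so it also describes the varieties on which they collide. Take $X$ as in Subsection \ref{sec:flow}. Let $Y\subset X$ be defined by any set of relations $f(x(a))=y(b)$, with $a\in A_c$ and $b\in A$. Let $\widehat Y$ be the space of quadruples $(f,x,y,\gamma)$, where $(f,x,y)\in Y$ and $\gamma$ is a continuous path in $\Conf_A$ from $y$ to $x$. Let $Z\subset\widehat Y$ be the set on which $\gamma$ is constant. For example, $Z$ can be the whole variety of polynomials with a marked critical point of exact period $|A|$, modulo affine conjugacy.

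\begin{theorem}\label{thm:models}
The inclusion $Z\to\widehat Y$ is a weak homotopy equivalence.
\end{theorem}

\begin{proof}
Consider a map from a disc to $\widehat Y$ that sends the boundary into $Z$. Replace each path by its Bernstein polynomial of a fixed large order. This preserves endpoints and constant paths. Since $\Conf_A$ is open in an affine space, the new map is homotopic to the old one relative to the boundary. We now have a continuous family of data. The relations defining $Y$ are preserved in Proposition \ref{pro:flow}. So $s\mapsto(f_s,x_s,y_s,(y_{s+t})_{t\in[0,1]})$ deforms the disc into $Z$, relative to its boundary.
\end{proof}

\appendix
\section{The proof of Proposition \ref{pro:contraction}}

Implied constants depend only on $D$ and $N$. The function
\[
\zeta\longmapsto\frac1{(\zeta-x)(\zeta-z)}-\frac{\mathbf 1_{\{|\zeta-x|>|z-x|\}}}{(\zeta-x)^2}
\]
is integrable, and by scaling its $L^1$ norm does not depend on $x\ne z$. Hence \eqref{eq:potential} gives, for $0<r=|z-x|\le r'=|z'-x|$,
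\begin{equation}\label{eq:annulus}
V[x,z']-V[x,z]=\frac1\pi\int_{r<|\zeta-x|<r'}\frac{\mu(\zeta)}{(\zeta-x)^2}\,dA+O(\|V\|).
\end{equation}
In particular,
\begin{equation}\label{eq:log}
V[x,z']-V[x,z]=O\big(\|V\|\,(1+\log(r'/r))\big).
\end{equation}
For a function $\eta$ on $E$, put $W_E(\eta)=\max_{a\in E}\diam\{\eta[a,a']:a'\in E\setminus\{a\}\}$.

\begin{lemma}\label{lem:extension}
We have $W(\ext\eta)\le W_E(\eta)+O(\|\eta\|_E)$.
\end{lemma}

\begin{proof}
We may assume $\|\eta\|_E=1$. By \eqref{eq:extremal}, the field $V=\ext\eta$ has coefficient $\bar q/|q|$, where $q$ has fewer than $2N$ zeros and poles in $\C$.

Fix $x\in\C$, and let $\rho_j$ be the distances from $x$ to these zeros and poles. Let $k(\rho)$ be the number of zeros minus the number of poles in the disc $|\zeta-x|<\rho$. We approximate each linear factor $\zeta-z_j$ of $q$ by $\zeta-x$ if $\rho_j<\rho$, and by $x-z_j$ if $\rho_j>\rho$. This gives
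\[
\frac{\bar q}{|q|}(x+\rho e^{i\theta})=\omega(\rho)\,e^{-ik(\rho)\theta}+O\Big(\sum_j\min\{\rho/\rho_j,\ \rho_j/\rho\}\Big),
\]
where $|\omega|=1$ and $\omega$ is constant between consecutive radii $\rho_j$. The error term has bounded integral with respect to $d\rho/\rho$. The main term contributes to \eqref{eq:annulus} only where $k(\rho)=-2$. Hence
\[
V[x,z]=\mathrm{const}+S(|z-x|)+O(1),\qquad S(r)=\int_1^r2\,\omega(\rho)\,\mathbf 1_{\{k(\rho)=-2\}}\,\frac{d\rho}\rho .
\]

Suppose first that $x=a\in E$. Let $t_1<\dots<t_l$ be the distances from $a$ to the other points of $E$. The function $k$ is nondecreasing between consecutive $t_i$ and beyond $t_l$. We have $k\ge-1$ below $t_1$. We have $k\le-3$ beyond $t_l$, because $q=O(z^{-3})$ at infinity. So $S$ is constant on these two outer ranges. Between $t_i$ and $t_{i+1}$, the set $\{k=-2\}$ is an interval on which $\omega$ is constant, so $S$ runs along the segment from $S(t_i)$ to $S(t_{i+1})$. Therefore every $V[a,z]$ lies within $O(1)$ of the convex hull of the numbers $\eta[a,a']$.

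Now let $x\notin E$, let $a$ be a nearest point of $E$, and put $\delta=|x-a|$. Since $k\ge0$ below $\delta$, we have $V[x,z]=V[x,a]+O(1)$ for $|z-x|\le2\delta$. For $|z-x|>2\delta$, estimate \eqref{eq:log} at the base point $z$ gives $V[x,z]=V[a,z]+O(1)$. So every $V[x,z]$ lies within $O(1)$ of the same convex hull, whose diameter is at most $W_E(\eta)$.
\end{proof}

\begin{lemma}\label{lem:half}
Let $\wt V=F^*V$. Then $W(\wt V)\le W(V)+O(\|V\|)$. If $E$ is adapted to $F$, then
\[
W_E(\wt V)\le\tfrac12W(V)+O(\|V\|).
\]
\end{lemma}

\begin{proof}
Fix $a\in\C$, and put $n=\deg F$. Let $b_1=a,b_2,\dots,b_n$ be the roots of $F-F(a)$, with multiplicity, ordered so that $r_j=|b_j-a|$ is nondecreasing. If $P$ is the polynomial \eqref{eq:polynomial}, then
\[
V[F(z),F(a)]-\sum_j\wt V[z,b_j]=\frac{P(z)-V(F(a))}{F(z)-F(a)}+\sum_j\frac{\wt V(b_j)}{z-b_j}.
\]
The right side is rational and bounded at infinity. By \eqref{eq:log}, the left side grows at most logarithmically at each $b_j$. So both sides are constant in $z$.

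For each $r>0$, choose $z_r$ with $|z_r-a|=r$ and $|z_r-b_j|\ge r/n$ for all $j$. This is possible because each root excludes an arc of angle at most $\pi/n$. Then $|z_r-b_j|$ is comparable to $\max(r,r_j)$. Apply \eqref{eq:log} at the base point $z_r$ if $r_j\le r$, or at $b_j$ if $r_j>r$, and then at $a$. We get
\[
\wt V[z_r,b_j]=\wt V[a,a+\max(r,r_j)]+O(\|V\|).
\]
Fix a complex number $\omega$ of modulus one, and put
\[
u(r)=\re\big(\omega\,\wt V[a,a+r]\big),\qquad U(r)=\sum_ju(\max(r,r_j)).
\]
The last two paragraphs show that $\osc U\le W(V)+O(\|V\|)$.

Let $e\in\{1,2\}$, and let $I\subset(0,\infty)$ be a compact interval with $\min I\ge r_e$. Let $r^+$ and $r^-$ be points where $u|_I$ attains its maximum and its minimum. Every term of
\[
U(r^+)-U(r^-)=\sum_j\big(u(\max(r^+,r_j))-u(\max(r^-,r_j))\big)
\]
is nonnegative. Indeed, the term vanishes if $r_j\ge\max(r^+,r^-)$. Otherwise both arguments lie in $I$, and either the first is $r^+$ or the second is $r^-$. The first $e$ terms are equal to $\osc_Iu$. So $e\cdot\osc_Iu\le\osc U$. Varying $I$ and $\omega$, and using \eqref{eq:log} once more, we obtain
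\begin{equation}\label{eq:osc}
\diam\{\wt V[a,z]:z\ne a,\ |z-a|\ge r_e\}\le W(V)/e+O(\|V\|).
\end{equation}
The case $e=1$ is the first assertion.

Now let $E$ be adapted to $F$. Take $a\in E$, let $a'$ be a nearest other point of $E$, and put $\delta=|a-a'|$. We claim that $r_2\le n\delta$. This is clear if $F'(a)=0$ or $F(a')=F(a)$. In the remaining case $F'(a')=0$, since $E$ is adapted, and so $\sum_j1/(a'-b_j)=0$. Then $|a'-b_j|\le(n-1)\delta$ for some $j\ge2$, which proves the claim. The second assertion now follows from \eqref{eq:osc} with $e=2$, together with \eqref{eq:log} for the distances between $\delta$ and $n\delta$.
\end{proof}

\begin{lemma}\label{lem:strict}
For every $M>0$ there is $\lambda_0=\lambda_0(D,N,M)<1$ with the following property. If $E$ is adapted to $F$, $\|V\|\le1$ and $W(F^*V)\le M$, then $\|F^*V|_E\|_E\le\lambda_0$.
\end{lemma}

\begin{proof}
We first show that, for $q\in Q(E)$,
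\begin{equation}\label{eq:thick}
|\langle q,F^*V\rangle|=O\Big(M\sup_z|q(z)|\dist(z,E)^2\Big).
\end{equation}
Call the supremum $\kappa$, and take a spanning tree on $E$ of minimal Euclidean length. Since $\sum r_e=0$, the pairing is the sum over the edges $[e,e']$ of
\[
s\cdot\big(F^*V(e)-F^*V(e')\big),
\]
where $s$ is the sum of the coefficients $r_{e''}$ over the side of the tree that contains $e$. By minimality, the two sides are at distance $\ell=|e-e'|$ from each other. Integrate $q$ over the boundary of the $\ell/3$-neighborhood of one side. This gives $s=O(\kappa/\ell)$. As $F^*V$ is $2M$-Lipschitz, \eqref{eq:thick} follows.

Suppose that the lemma fails. Then there are $F_\nu$, $E_\nu$, coefficients $\mu_\nu$ with $\|\mu_\nu\|_\infty\le1$, and $q_\nu\in Q(E_\nu)$ with $\|q_\nu\|=1$, such that
\begin{equation}\label{eq:equality}
\int_\C\big(|q_\nu|-\re(q_\nu\,F_\nu^*\mu_\nu)\big)\,dA\longrightarrow0 .
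\end{equation}
By \eqref{eq:thick}, there are points $z_\nu$ at which $|q_\nu(z_\nu)|\dist(z_\nu,E_\nu)^2$ is bounded below.

Change the affine coordinate in the source so that $z_\nu=1$ and a nearest point of $E_\nu$ is $0$. Here $q_\nu$ is transformed as a quadratic differential and $\mu_\nu$ as a Beltrami coefficient. Change the affine coordinate in the target so that $F_\nu(0)=0$ and the largest coefficient of $F_\nu$ has modulus one. These changes preserve \eqref{eq:equality}.

Pass to a subsequence. Then $F_\nu$ tends to a nonconstant polynomial $G$, and $\mu_\nu$ tends to some $\mu$ in the weak-$*$ topology. Each point of $E_\nu$ converges or tends to infinity. Away from the finite limit set, which does not contain $1$, the functions $q_\nu$ converge locally uniformly to an integrable function $q$ with $q(1)\ne0$. So $q$ is rational, and its finite poles are simple and are limits of points of $E_\nu$. The integrand in \eqref{eq:equality} is nonnegative, so we may pass to the limit on discs where $G$ is univalent and $q$ has no pole. This gives
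\[
G^*\mu=\bar q/|q|\quad\text{almost everywhere}.
\]

We finish with the pole count of Douady and Hubbard \cite{DH}. For every local inverse branch $h$ of $G$, the function $(q\circ h)(h')^2$ has the argument of $\bar\mu$. Hence the sum $q_*$ of these functions over all branches is not zero. It is rational and integrable, so it has at least three finite poles, all simple. The rational function $(q_*\circ G)(G')^2/q$ is positive almost everywhere, so it is constant. It follows that the finite poles of $q$ are exactly the noncritical $G$-preimages of the finite poles of $q_*$.

Each finite pole of $q$ is thus a limit of points of $E_\nu$ that are not critical for $F_\nu$. Since $E_\nu$ is adapted to $F_\nu$, the polynomial $G$ sends all finite poles of $q$ to one point. So $q_*$ has two finite poles all of whose preimages are critical. The fiber over each of them contains at least $\frac12\deg G$ critical points, counted with multiplicity. This is impossible, since $G$ has only $\deg G-1$ of them.
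\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:contraction}]
Let $C_0\ge1$ bound the implied constants in Lemmas \ref{lem:extension} and \ref{lem:half}, and put $R=8C_0$. Lemma \ref{lem:extension} gives (1), and the first assertion of Lemma \ref{lem:half} gives (2).

For (3), we may assume $\NNN(V)\le1$. Put $\eta=F^*V|_E$. Since $W(F^*V)\le2R$, Lemma \ref{lem:strict} gives
\[
\|\ext\eta\|=\|\eta\|_E\le\lambda_0(D,N,2R)<1.
\]
Lemmas \ref{lem:extension} and \ref{lem:half} give
\[
W(\ext\eta)\le W_E(\eta)+C_0\le R/2+2C_0=3R/4.
\]
So (3) holds with $\lambda=\max\{\lambda_0,3/4\}$.
\end{proof}

\end{document}
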